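\documentclass[11pt,oneside]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools,bm}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
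\newcommand{\maj}{\mathfrak{M}}
\newcommand{\ex}{\bm{e}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\ord}{ord}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}
\title[Maximally modulated discrete Radon operators]
{Oscillation estimates for maximally modulated discrete singular Radon operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $\ell^p$ estimates, for all $p\in(1,\infty)$, for discrete singular Radon transforms along arbitrary polynomial mappings with a pointwise supremum over polynomial phases. The only assumption is that the phases do not resonate with the mapping. The estimates hold for the oscillation and the $r$-variation of the truncations. This is a discrete theorem of Pierce--Yung type in every dimension. It extends both the Ionescu--Wainger theorem and Krause's discrete Stein--Wainger theorem, and it gives a Wiener--Wintner theorem for singular series along polynomial orbits. The main new ingredient is a Weyl inequality for phases that vary arbitrarily from point to point.
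\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper shows that the oscillation inequality for discrete singular Radon transforms remains true when the kernel carries a polynomial phase chosen separately at each point.

Fix $k\ge1$ and an open convex set $\Omega\subset\RR^k$ with $B(0,c_\Omega)\subseteq\Omega\subseteq B(0,1)$, and put $\Omega_t:=t\Omega$. As in \cite{Sl}, the kernel $K\colon\RR^k\setminus\{0\}\to\CC$ satisfies, for some $\sigma\in(0,1]$,
\begin{equation}\label{eq:K}
\abs{K(x)}\le\abs{x}^{-k},\qquad
\int_{\Omega_t\setminus\Omega_s}K=0,\qquad
\abs{K(x)-K(x+y)}\le\abs{y}^\sigma\abs{x}^{-k-\sigma}
\end{equation}
whenever $0<s<t$ and $\abs y\le\abs x/2$.

We call a finite-dimensional real space of polynomials on $\RR^k$ \emph{graded} if it is spanned by non-constant homogeneous polynomials with integer coefficients. Throughout, $\calU$ and $\calV$ are nonzero graded spaces satisfying the \emph{non-resonance condition}
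\begin{equation}\label{eq:NR}
\calU\cap\calV=\{0\}.
\end{equation}
Let $\calP\colon\ZZ^k\to\ZZ^d$ be a mapping whose components lie in $\calU$ and have integer coefficients. With $\ex(z):=e^{2\pi iz}$ and $Q\in\calV$, set
\[
H_t^{\calP,Q}f(x):=\sum_{y\in\Omega_t\cap\ZZ^k\setminus\{0\}}f(x-\calP(y))\,\ex(Q(y))K(y),\qquad x\in\ZZ^d.
\]
For a family $(a_t)_{t>0}$ and a sequence $I=(0<I_1\le\dots\le I_{J+1})$, the oscillation and the $r$-variation are
\[
O^2_{I,J}(a_t):=\Big(\sum_{j=1}^J\sup_{I_j\le t\le I_{j+1}}\abs{a_t-a_{I_j}}^2\Big)^{1/2},\qquad
V^r(a_t):=\sup_{s_0<\dots<s_n}\Big(\sum_{j=1}^n\abs{a_{s_j}-a_{s_{j-1}}}^r\Big)^{1/r}.
\]
The following is our main result.

\begin{theorem}\label{Thm1}
For $p\in(1,\infty)$ and $r\in(2,\infty)$ there is a constant $C$, depending only on $p,r,\calU,\calV,c_\Omega,\sigma$, such that every $f\in\ell^p(\ZZ^d)$ satisfies
\begin{equation}\label{eq:main}
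\sup_{I,J}\norm[\Big]{\sup_{Q\in\calV}O^2_{I,J}(H_t^{\calP,Q}f)}_{\ell^p(\ZZ^d)}
+\norm[\Big]{\sup_{Q\in\calV}V^r(H_t^{\calP,Q}f)}_{\ell^p(\ZZ^d)}\le C\norm f_{\ell^p(\ZZ^d)}.
\end{equation}
In particular, $f\mapsto\sup_{Q\in\calV}\sup_{t>0}\abs{H_t^{\calP,Q}f}$ is bounded on $\ell^p(\ZZ^d)$.
\end{theorem}

\noindent The theorem covers, for instance, the following pairs, with phases of any fixed degree.
\begin{enumerate}
\item The parabola $\calP(n)=(n,n^2)$, with all phases $\lambda_3n^3+\dots+\lambda_Dn^D$.
\item The squares $\calP(n)=n^2$, with all phases $\lambda_1n+\lambda_3n^3+\dots+\lambda_Dn^D$.
\item The paraboloid $\calP(y)=(y,\abs y^2)$, with all $Q$ such that $Q$, $\nabla Q$ and $\Delta Q$ vanish at $0$.
\item Any family of monomials $\calP$, with all phases built from the remaining monomials.
\end{enumerate}

By transference we obtain convergence for uncountably many phases outside a single null set.

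\begin{theorem}\label{Thm2}
Let $S_1,\dots,S_d$ be commuting invertible measure-preserving transformations of a $\sigma$-finite space $X$, and write $S^n:=S_1^{n_1}\cdots S_d^{n_d}$. Then \eqref{eq:main} holds on $L^p(X)$ for the operators
\begin{equation}\label{eq:erg}
\sum_{y\in\Omega_t\cap\ZZ^k\setminus\{0\}}f(S^{\calP(y)}x)\,\ex(Q(y))K(y).
\end{equation}
If $f\in L^p(X)$ and $p\in(1,\infty)$, then for almost every $x$ the sums \eqref{eq:erg} converge as $t\to\infty$ for all $Q\in\calV$ simultaneously.
\end{theorem}

\noindent For example, at almost every $x$ the series $\sum_{n\ne0}f(S^{n^2}x)\ex(n\theta)/n$, summed symmetrically, converges for every $\theta\in\RR$. The continuous analogue follows by a limiting argument.

\begin{theorem}\label{Thm3}
Let $\calP\colon\RR^k\to\RR^d$ have components in $\calU$. Then \eqref{eq:main} holds on $L^p(\RR^d)$ for
\[
\calH_t^{\calP,Q}f(x):={\rm p.v.}\int_{\Omega_t}f(x-\calP(y))\,\ex(Q(y))K(y)\dif y,\qquad f\in C_c^\infty(\RR^d).
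\]
\end{theorem}

\noindent We also obtain bounds for discrete Radon transforms with completely rough variable coefficients.

\begin{corollary}\label{Cor}
For each $x\in\ZZ^d$ let $\calQ_x\colon\ZZ^k\to\ZZ^{d'}$ be any mapping with components in $\calV$. The operator
\[
f\mapsto\sum_{y\in\Omega_t\cap\ZZ^k\setminus\{0\}}f\big(x-\calP(y),x'-\calQ_x(y)\big)K(y)
\]
is bounded on $\ell^2(\ZZ^d\times\ZZ^{d'})$, uniformly in $t$ and in the choice of $(\calQ_x)$.
\end{corollary}

All of this rests on a single-scale inequality. Let $\calP=(P_1,\dots,P_d)$ and $\calQ=(Q_1,\dots,Q_m)$ be bases of $\calU$ and $\calV$ consisting of homogeneous integer polynomials. For $t\in\NN$, a box (a product of intervals) $B\subseteq[-1,1]^k$ and $\lambda\in\TT^m$, put
\[
A_{t,B}^\lambda f(x):=t^{-k}\sum_{y\in tB\cap\ZZ^k}f(x-\calP(y))\,\ex(\lambda\cdot\calQ(y)).
\]
The set of major arcs $\maj_t(R)$ consists of the points $\lambda=a/q+\beta$ with $a\in\ZZ^m$, $1\le q\le R$ and $\abs{\beta_i}\le Rt^{-\deg Q_i}$ for all $i$.

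\begin{theorem}\label{Thm4}
There is $c>0$ such that for all $t\in\NN$, $R\ge1$ and boxes $B\subseteq[-1,1]^k$,
\[
\norm[\Big]{\sup_{\lambda\notin\maj_t(R)}\abs{A_{t,B}^\lambda f}}_{\ell^2(\ZZ^d)}\lesssim R^{-c}\norm f_{\ell^2(\ZZ^d)}.
\]
\end{theorem}

Condition \eqref{eq:NR} is necessary for Theorem~\ref{Thm4}. If $\xi\cdot\calP=\lambda\cdot\calQ\neq0$, then multiplying $f$ by $\ex(\xi\cdot x)$ cancels the phase. The maximal operator then has a modulation symmetry, as Carleson's operator does. We do not treat this resonant case.

\subsection{Historical background}
Without phases, boundedness on $\ell^p$ is the theorem of Ionescu and Wainger \cite{IW}. Variational estimates were proved in \cite{MST2,MSZ3}, and the uniform oscillation inequality by S{\l}omian \cite{Sl}. Since these results allow any polynomial mapping, they give \eqref{eq:main} with the supremum over $Q$ \emph{outside} the norm. Our task is to move it inside.

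On $\RR^k$ with $\calP(y)=y$, this was done by Stein and Wainger \cite{SW} for phases without linear terms, and by Lie \cite{Lie} and Zorin-Kranich \cite{ZK} for all phases. Pierce and Yung \cite{PY} began the study of the Radon case. They treated the paraboloid with $k\ge2$ and one free coefficient in each degree; see \cite{AMPY,Zha,Zhu} for later developments. For the parabola with a cubic phase see Beltran, Guo and Hickman \cite{BGH} and Hsu and Lie \cite{HL1}. The latter paper poses the non-resonant problem with several free coefficients, which Theorem~\ref{Thm3} covers for integer exponents. Resonant continuous operators are studied in \cite{Be,HL2}.

On the lattice, the case of a single free coefficient is due to Krause and Roos \cite{KR1,KR2}. The closest earlier result is Krause's theorem \cite{Kr}, which is the maximal estimate of Theorem~\ref{Thm1} for $\calP(y)=y$ and $C^1$ kernels. That paper also contains the corresponding case of Corollary~\ref{Cor}. Related Wiener--Wintner theorems appear in \cite{LT,Kr2,BJT}, and the primes are considered in \cite{FKMS}. We have not found any case of Theorem~\ref{Thm1} with a nonlinear $\calP$ in the literature.

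The lattice proofs just mentioned use $TT^*$. The kernel of $TT^*$ is an exponential sum over the points common to two translates of $\calP(\ZZ^k)$. Two translates of a parabola share at most one point, so there is no sum left to estimate. We prove Theorem~\ref{Thm4} instead by the degree lowering method of Peluse and Prendiville \cite{Pe,PP}, which Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} adapted to commuting transformations. Our starting point is the Gowers norm estimate of Kravitz, Kuca and Leng \cite{KKL}. We then remove the coordinates of $\calP$ one at a time and turn each into an additional phase; condition \eqref{eq:NR} is what keeps this induction running.

In passing to all scales we sort the phases by arithmetic height, as in \cite{Kr}, and factor out the Gauss sums, as in \cite{MSW,KR1}. The multi-frequency estimates follow \cite{MSZ3,Sl}. A Tomas--Stein argument lets us replace the supremum over rational phases by a sum.

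\section{Preliminaries}
\subsection{Basic notation}
From now on $\abs\cdot$ is the maximum norm on vectors, $[n]:=\{1,\dots,n\}$ and $2^\NN:=\{2,4,8,\dots\}$. Sums over $y$ run over lattice points, and $\EE$ denotes an average over a finite set. We write $\norm\cdot_v$ for the $\ell^v$ norm and $\hat f(\xi):=\sum_xf(x)\ex(x\cdot\xi)$.

Implicit constants may depend on $\calP,\calQ,c_\Omega,\sigma,r$, on Lebesgue exponents, and on two auxiliary parameters $\tau,\varrho$. The letters $c,c_1,c_v$ denote small positive exponents that are \emph{independent of $\tau$ and $\varrho$}. The values of $c$ and $c_v$ may change from line to line.

Until Section~\ref{sec:5}, $\calP$ and $\calQ$ are homogeneous bases as in Theorem~\ref{Thm4}. We choose $\calP$ to be a $\ZZ$-basis of the integer polynomials in $\calU$. By \eqref{eq:NR}, the components of $(\calP,\calQ)$ are linearly independent. We abbreviate $H_t^\lambda:=H_t^{\calP,\lambda\cdot\calQ}$.

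\subsection{Seminorms and known estimates}
Let $\calN$ denote either $V^r$ or $O^2_{I,J}$. All estimates will be uniform in $I$ and $J$. For a closed interval $E$, let $\pi_E(t)$ be the point of $E$ nearest to $t$, and put $\calN(a_t:t\in E):=\calN(a_{\pi_E(t)})$. This quantity is subadditive when $E$ is cut into consecutive intervals. Moreover
\begin{equation}\label{eq:N}
\calN\le V^2\le V^1,\qquad \calN(a_t:t\in E')\le2\calN(a_t:t\in E)\quad\text{for }E'\subseteq E.
\end{equation}
For the oscillation, the last inequality holds because $\pi_{E'}$ either maps a block $[I_j,I_{j+1}]$ into itself or is constant on it. Composing with a nondecreasing map of $t$ does not increase $V^r$, and for the oscillation it only changes the sequence $I$.

By monotone convergence we may keep $t$ in a bounded range. Operators followed by a seminorm or a supremum are then linear maps into $\ell^v(\ZZ^d;\mathcal X)$ for a fixed normed space $\mathcal X$, and we interpolate them by the Riesz--Thorin theorem. Put
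\[
\calM f(x):=\sup_{t\ge1}t^{-k}\sum_{\abs y\le t}\abs{f(x-\calP(y))}.
\]

\begin{theorem}[\cite{Bo,MST1,MSZ2,MSZ3,Sl}]\label{thm:known}
For every $v\in(1,\infty)$,
\[
\norm{\calM f}_v+\sup_{\lambda\in\TT^m}\norm{\calN(H_t^\lambda f)}_v\lesssim\norm f_v,\qquad
\norm{\calN(\calH_t^{\calP,0}f)}_{L^v(\RR^d)}\lesssim\norm f_{L^v(\RR^d)}.
\]
\end{theorem}

\noindent The bound for fixed $\lambda$ is the ergodic form of the unmodulated theorem for the mapping $(\calP,\calQ)$. One applies it to $f(x)\ex(z)$ on $\ZZ^d\times\TT$, with shifts in $x$ and rotations by the $\lambda_i$ in $z$. The paper \cite{Sl} uses half-open blocks. Closed blocks are covered by passing to the even and odd subsequences of $I$.

\subsection{Exponential sums}
Let $\Phi=(\Phi_1,\dots,\Phi_n)$ be linearly independent, non-constant, homogeneous integer polynomials. In applications $\Phi$ is $\calP$, $\calQ$ or $(\calP,\calQ)$. Write $t\circ\zeta:=(t^{\deg\Phi_i}\zeta_i)_i$, and let $\ord\alpha$ be the order of $\alpha\in(\QQ/\ZZ)^n$. In accordance with the introduction,
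\[
\maj_t(R):=\{\alpha+\zeta\in\TT^n:\ord\alpha\le R,\ \abs{t\circ\zeta}\le R\}.
\]
Note that $\maj_t(R)=\TT^n$ when $R\ge t^{\max\deg\Phi_i}$.

For $\delta\in2^{-\NN}$ let $\mathcal B_\delta$ be the partition of $[-1,1)^k$ into cubes of side $\delta$. If $\delta t\ge1$, $t/2\le s\le u\le t$ and $v>1$, then every function $F$ satisfies
\begin{equation}\label{eq:box}
\abs[\Big]{\sum_{y\in\Omega_u\setminus\Omega_s}K(y)F(y)}\lesssim
\sum_{B\in\mathcal B_\delta}\abs[\Big]{t^{-k}\sum_{y\in tB}F(y)}
+(\delta^\sigma+\delta^{1/v'})\Big(t^{-k}\sum_{\abs y\le t}\abs{F(y)}^v\Big)^{1/v}.
\end{equation}
To see this, freeze $K$ on each cube $tB$ contained in $\Omega_u\setminus\Omega_s$. The cubes meeting the boundary contain $O(\delta t^k)$ lattice points by convexity, and there we use H\"older's inequality.

We use Weyl's inequality in the following form; see \cite[Section 3 and Appendix A]{Kr} or \cite[Appendix A]{MSZ3}. Let $\phi=\sum_\gamma\phi_\gamma y^\gamma$ be a real polynomial and $0<\delta<1/2$, and suppose $\abs{\sum_{y\in tB}\ex(\phi(y))}\ge\delta t^k$. Then some $q\le\delta^{-C}$ satisfies $\operatorname{dist}(q\phi_\gamma,\ZZ)\le\delta^{-C}t^{-(\gamma_1+\dots+\gamma_k)}$ for all $\gamma\ne0$. Here $C$ depends only on $k$ and $\deg\phi$.

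For $\phi=\omega\cdot\Phi$, linear independence shows that a fixed multiple of $\omega_i$ is an integer combination of the coefficients of degree $\deg\Phi_i$. Together with \eqref{eq:box}, this gives for $t/2\le s\le t$
\begin{equation}\label{eq:weyl}
\abs[\Big]{t^{-k}\sum_{y\in tB}\ex(\omega\cdot\Phi(y))}+\abs[\Big]{\sum_{y\in\Omega_t\setminus\Omega_s}\ex(\omega\cdot\Phi(y))K(y)}\lesssim R^{-c},\qquad\omega\notin\maj_t(R).
\end{equation}

For $q=\ord\alpha$, put $G(\alpha):=\EE_{y\in[q]^k}\ex(\alpha\cdot\Phi(y))$, and let $\mathcal I_B(\zeta):=\int_B\ex(\zeta\cdot\Phi(y))\dif y$. Splitting $y$ into residue classes and comparing sums with integrals gives
\begin{align}
t^{-k}\sum_{y\in tB}\ex((\alpha+\zeta)\cdot\Phi(y))&=G(\alpha)\mathcal I_B(t\circ\zeta)+O\big(q(1+\abs{t\circ\zeta})/t\big),\label{eq:R1}\\
\sum_{y\in\Omega_t\setminus\Omega_s}\ex((\alpha+\zeta)\cdot\Phi(y))K(y)&=G(\alpha)\int_{\Omega_t\setminus\Omega_s}\ex(\zeta\cdot\Phi)K+O\big((q/t)^\sigma+q\abs{t\circ\zeta}/t\big).\label{eq:R2}
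\end{align}
Letting $t\to\infty$ in \eqref{eq:weyl} and \eqref{eq:R1}, and using the integral version of \eqref{eq:box}, we obtain
\begin{equation}\label{eq:decay}
\abs{G(\alpha)}\lesssim(\ord\alpha)^{-c},\qquad
\abs{\mathcal I_B(\zeta)}\lesssim\abs\zeta^{-c},\qquad
\abs[\Big]{\int_{\Omega_t\setminus\Omega_s}\ex(\zeta\cdot\Phi)K}\lesssim\abs{t\circ\zeta}^{-c}.
\end{equation}
For $\Phi=(\calP,\calQ)$ we write $G(\theta,\alpha)$, with $\theta\in\TT^d$ and $\alpha\in\TT^m$.

\subsection{Ionescu--Wainger multiplier theorem}
We use the version in \cite[Section 2]{MSZ3}.

\begin{theorem}\label{thm:IW}
For every $\varrho>0$ there are increasing sets $\Sigma_N\subset(\QQ/\ZZ)^d$, $N\ge2$, with the following properties. The set $\Sigma_N$ contains all elements of order at most $N$, and its elements have order at most $\max\{N,e^{N^\varrho}\}$. Let $v\in(1,\infty)$, and let $\Theta$ be a Hilbert space valued multiplier supported in $\abs\zeta<e^{-N^{2\varrho}}/2$ with norm $A$ on $L^v(\RR^d)$. Then $\sum_{\theta\in\Sigma_N}\Theta(\xi-\theta)$ has norm $O_{v,\varrho,d}(A\log N)$ on $\ell^v(\ZZ^d)$.
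\end{theorem}

We also need the sampling principle \cite[Corollary 2.1]{MSW}. If $\Theta$ takes values in a finite-dimensional Banach space and is supported in $\abs\zeta<1/(2q)$, then $\sum_{\theta\in q^{-1}\ZZ^d}\Theta(\xi-\theta)$ has norm on $\ell^v(\ZZ^d)$ at most $C_d$ times the norm of $\Theta$ on $L^v(\RR^d)$.

\section{Proof of Theorem~\ref{Thm1} for a homogeneous basis}
In this section we assume Theorem~\ref{Thm4}, which is proved in Section~\ref{sec:4}. Fix $p$, and choose $\tau\in(0,1)$ with $(1-\tau)\min\{p,2\}>1$. Put $t_n:=2^{n^\tau}$ for $n\ge0$. Let $[t]:=t_n$ for $t_n\le t<t_{n+1}$, and $[t]:=1$ for $t<1$.

Let $\varrho>0$ be small. For $N\in2^\NN$ let $L=L(N)$ be the least power of two with $L\ge\max\{2N,e^{N^{2\varrho}}\}$, and put
\[
L_i=L_i(N):=L^{(d+7)^i},\qquad i=1,2,3.
\]
Then $N^{2\varrho}\le\log L_3\lesssim N^{2\varrho}$. The set $\Sigma_N$ is $L^{-2}$-separated and has at most $L^{d+1}$ elements.

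Fix a smooth $\eta\colon\RR^d\to[0,1]$ that equals $1$ on $\abs\zeta\le1/4$ and is supported in $\abs\zeta<1/2$. Let $\Psi_t$ be the multiplier of $\calH_t^{\calP,0}$. We define $\Pi_s^N$, for $s\ge L_2$, and $S_t^N$ as the operators with the multipliers
\[
\sum_{\theta\in\Sigma_N}\eta(s\circ(\xi-\theta))\qquad\text{and}\qquad
\sum_{\theta\in\Sigma_N}\Psi_t(\xi-\theta)\,\eta(L_2\circ(\xi-\theta)).
\]
Finally, put
\[
\mu^\alpha:=A^\alpha_{L_1,(0,1]^k},\qquad \calF_R:=\{\alpha\in(\QQ/\ZZ)^m:R/2<\ord\alpha\le R\}.
\]

\subsection{Multi-frequency estimates}
\begin{lemma}\label{lem:multi}
For every $v\in(1,\infty)$,
\[
\norm[\Big]{\sup_{s\in2^\NN,\,s\ge L_2}\abs{\Pi_s^Nf}}_v+\norm[\big]{\calN(S_{[t]}^Nf)}_v\lesssim N^{3\varrho}\norm f_v.
\]
\end{lemma}

\begin{proof}
Both families have multipliers $\sum_{\theta\in\Sigma_N}\Theta_n(\xi-\theta)$, $n\ge0$, where $\Theta_n(\zeta)$ is $\eta((2^nL_2)\circ\zeta)$ or $\Psi_{t_n}(\zeta)\eta(L_2\circ\zeta)$. On $L^v(\RR^d)$ the family $(\Theta_n)$ satisfies the corresponding maximal or seminorm estimate. The square function formed from $\Theta_{n_{i+1}}-\Theta_{n_i}$ is also bounded there, uniformly over increasing sequences $(n_i)$. These facts are classical for the first family. For the second they follow from Theorem~\ref{thm:known}, since the oscillation dominates this square function.

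\emph{Small scales.} Let $2^l$ be the least power of two with $2^l\ge L^{3/\tau}$. The Rademacher--Menshov inequality \cite[Lemma 2.5]{MSZ2} states that
\[
V^2(a_n:0\le n\le2^l)\le\sqrt2\sum_{i=0}^l\Big(\sum_{0\le j<2^{l-i}}\abs{a_{(j+1)2^i}-a_{j2^i}}^2\Big)^{1/2}.
\]
By Theorem~\ref{thm:IW} each square function has norm $O(\log N)$, and so does $\Pi^N_{L_2}$. As $l\lesssim N^{2\varrho}$, the range $n\le2^l$ contributes $O(N^{3\varrho})$.

\emph{Large scales.} Let $q:=L!$. For $n\ge2^l$ we have $q\le t_n^{1/2}$. For $n>2^l$ the function $(\Theta_n-\Theta_{n-1})(\zeta)(1-\eta(4q\zeta))$ vanishes for the first family, and is $O(t_n^{-c})$ for the second by \eqref{eq:decay}. By Theorem~\ref{thm:IW} and interpolation, the associated operators have norms $O(t_n^{-c_v}\log N)$ on $\ell^v$. These are summable in $n$.

The remaining multiplier factors as
\[
\Big(\sum_{\theta\in q^{-1}\ZZ^d}(\Theta_n-\Theta_{2^l})(\xi-\theta)\,\eta(4q(\xi-\theta))\Big)
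\Big(\sum_{\theta\in\Sigma_N}\eta(2q(\xi-\theta))\Big).
\]
The first factor satisfies the required estimate by the sampling principle. The second does not depend on $n$ and has norm $O(\log N)$.
\end{proof}

\subsection{Gauss sums}
\begin{lemma}\label{lem:gauss}
For $1\le R\le N$ and $v\in(1,\infty)$,
\[
\norm[\Big]{\sup_{\alpha\in\calF_R}\sup_{s\in2^\NN,\,s\ge L_2}\abs{\mu^\alpha\Pi_s^Nf}}_v
+\norm[\Big]{\sup_{\alpha\in\calF_R}\calN(\mu^\alpha S_{[t]}^Nf)}_v\lesssim R^{-c_v}N^{3\varrho}\norm f_v.
\]
\end{lemma}

\begin{proof}
The two terms are treated in the same way, so we consider the second. By Minkowski's inequality,
\[
\sup_\alpha\calN(\mu^\alpha S_{[t]}^Nf)\le\mu^0\big(\calN(S_{[t]}^Nf)\big).
\]
This gives the estimate without the factor $R^{-c_v}$ for every $v$. By interpolation it suffices to obtain that factor for one exponent, and we may assume $R\ge2$.

If $\alpha,\alpha'\in\calF_R$ and $q=\ord(\alpha-\alpha')$, then $q\le R^2$. By \eqref{eq:R1} and \eqref{eq:decay},
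\[
\abs[\big]{\EE_{y\in[L_1]^k}\ex((\alpha-\alpha')\cdot\calQ(y))}\lesssim q^{-c}.
\]
At most $q^m$ elements have order $q$. Hence for a large fixed $u$ this kernel is bounded in $\ell^{u/2}$. By Young's inequality it maps $\ell^{u'}(\calF_R)$ to $\ell^u(\calF_R)$. The $TT^*$ argument now gives the pointwise bound
\[
\sum_{\alpha\in\calF_R}\abs{\mu^\alpha f}^u\lesssim(\mu^0\abs f^2)^{u/2}.
\]

No element of $\calF_R$ lies in $\maj_{L_1}(R/2)$. Theorem~\ref{Thm4}, interpolated with the trivial $\ell^\infty$ bound, gives $\norm{\sup_\alpha\abs{\mu^\alpha f}}_{2u}\lesssim R^{-c}\norm f_{2u}$. By the Cauchy--Schwarz inequality,
\[
\sum_{\alpha\in\calF_R}\norm{\mu^\alpha f}_{2u}^{2u}\lesssim\sum_x\sup_\alpha\abs{\mu^\alpha f}^u\,(\mu^0\abs f^2)^{u/2}\lesssim R^{-c}\norm f_{2u}^{2u}.
\]
For fixed $\alpha$ the operators $\mu^\alpha$ and $S_t^N$ commute. We bound the supremum over $\alpha$ by an $\ell^{2u}$ sum and apply Lemma~\ref{lem:multi} to each $\mu^\alpha f$. This proves the estimate for $v=2u$.
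\end{proof}

\subsection{Minor arcs}
We next insert a supremum over scales into Theorem~\ref{Thm4}.

\begin{proposition}\label{prop:minor}
For $v\in(1,\infty)$, $R\ge1$ and any box $B\subseteq[-1,1]^k$,
\[
\norm[\Big]{\sup_{t\in2^\NN}\sup_{\lambda\notin\maj_t(R)}\abs{A_{t,B}^\lambda f}}_v\lesssim R^{-c_v}\norm f_v.
\]
\end{proposition}

\begin{proof}
The operator is dominated by $\calM f$, so we may assume $v=2$ and $R\ge2$. We omit $B$, and $t$ is dyadic throughout. Let $\kappa\in(0,1)$ be a small constant independent of $\varrho$. For $t\ge L_3(N)$ put
\[
Y_t^{N,\lambda}:=\ind_{\maj_t(N^\kappa)}(\lambda)\,A_t^\lambda\,\Pi^N_{t/L_2(N)}.
\]

\emph{Step 1: a single scale.} We claim that
\begin{equation}\label{eq:single}
\norm[\Big]{\sup_\lambda\abs{(A_t^\lambda-Y_t^{N,\lambda})f}}_2\lesssim N^{-c_1}\norm f_2.
\end{equation}
For $\lambda\notin\maj_t(N^\kappa)$ this is Theorem~\ref{Thm4}. For the other $\lambda$ we must estimate $A_t^\lambda g$ with $g=f-\Pi^N_{t/L_2}f$.

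Write $\lambda=\alpha+\beta$ and round $t\circ\beta$ to a grid of mesh $N^{-\kappa}$. This costs $O(N^{-\kappa}A_t^0\abs g)$ and leaves $O(N^{(3m+1)\kappa})$ values of $\lambda$. Since $\hat g$ vanishes on $\maj_t(N)$, each value contributes $O(N^{-c}\norm f_2)$ by \eqref{eq:weyl} and Plancherel's theorem. So \eqref{eq:single} holds if $\kappa$ is small.

\emph{Step 2: telescoping.} Let $N_0$ be the largest dyadic number with $N_0^\kappa\le R$. There are $O(N_0^{2\varrho})$ scales $t<L_3(N_0)$, and for these we use Theorem~\ref{Thm4} directly.

For larger $t$, let $N(t)$ be the largest dyadic $N$ with $L_3(N)\le t$. If $\lambda\notin\maj_t(R)$, then $Y_t^{N_0,\lambda}=0$. Hence
\[
A_t^\lambda=(A_t^\lambda-Y_t^{N(t),\lambda})+\sum_{N_0<N\le N(t)}Z_t^{N,\lambda},\qquad Z_t^{N,\lambda}:=Y_t^{N,\lambda}-Y_t^{N/2,\lambda}.
\]
Each value $N$ of $N(t)$ occurs for $O(N^{2\varrho})$ scales. By \eqref{eq:single}, the first terms contribute $O(N_0^{2\varrho-c_1})$ in total. As $\varrho$ is at our disposal, it remains to prove
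\begin{equation}\label{eq:Z}
\norm[\Big]{\sup_{t\ge L_3}\sup_\lambda\abs{Z_t^{N,\lambda}f}}_2\lesssim N^{3\varrho-c}\norm f_2.
\end{equation}
From now on $L_i=L_i(N)$. We split $f=(f-\Pi^N_{tL_2}f)+\Pi^N_{tL_2}f$.

\emph{Step 3: the first part.} The function $Z_t^{N,\lambda}(f-\Pi_{tL_2}^Nf)$ depends only on $\hat f$ on the set
\[
U_t:=\{\theta+\zeta:\theta\in\Sigma_N,\ \abs{(t/L_2)\circ\zeta}\le1/2,\ \abs{(tL_2)\circ\zeta}>1/4\}.
\]
Each frequency lies in $O(\log L_2)$ of the sets $U_t$. We bound the supremum over $t$ by an $\ell^2$ sum and use \eqref{eq:single} for $N$ and $N/2$. The contribution is $O(N^{\varrho-c_1}\norm f_2)$.

\emph{Step 4: the second part.} Put $s:=tL_2$. We may assume $\lambda=\alpha+\beta$ with $\ord\alpha\le N^\kappa$ and $\abs{t\circ\beta}\le N^\kappa$. Comparing supports gives
\[
Z_t^{N,\lambda}\Pi_s^Nf=
\begin{cases}
A_t^\lambda\Pi_s^Nf,&\lambda\notin\maj_t((N/2)^\kappa),\\
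A_t^\lambda(\Pi_s^N-\Pi_s^{N/2})f,&\lambda\in\maj_t((N/2)^\kappa).
\end{cases}
\]
Let $g_\theta$ be the function with Fourier transform $\eta(s\circ(\xi-\theta))\hat f(\xi)$. Let $\calM_0$ be the Hardy--Littlewood maximal operator for the dilations $\circ$ on $\ZZ^d$. Then $\abs{g_\theta}\lesssim\calM_0f$, and by the mean value theorem applied to the kernel,
\[
g_\theta(x-\calP(y))=\ex(\theta\cdot\calP(y))g_\theta(x)+O(L_2^{-1}\calM_0f(x)),\qquad\abs y\le t.
\]
Therefore \eqref{eq:R1}, used at the scales $t$ and $L_1$, gives
\begin{equation}\label{eq:core}
\begin{aligned}
A_t^\lambda g_\theta&=G(\theta,\alpha)\mathcal I_B(t\circ\beta)g_\theta+O(L^2L_1^{-1}\calM_0f),\\
\mu^\alpha g_\theta&=G(\theta,\alpha)g_\theta+O(L^2L_1^{-1}\calM_0f).
\end{aligned}
\end{equation}
Summed over $\theta\in\Sigma_N$, the errors are $O(L^{-1}\calM_0f)$, which is acceptable.

Suppose first that $\lambda\notin\maj_t((N/2)^\kappa)$. The main term is $\mathcal I_B(t\circ\beta)\mu^\alpha\Pi_s^Nf$. If $\ord\alpha>(N/2)^\kappa$, then $\alpha\in\calF_{N^\kappa}$ and Lemma~\ref{lem:gauss} applies. Otherwise $\abs{t\circ\beta}>(N/2)^\kappa$. By \eqref{eq:decay} the main term is then $O(N^{-c}\mu^0(\sup_s\abs{\Pi_s^Nf}))$, and Lemma~\ref{lem:multi} applies.

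Suppose now that $\lambda\in\maj_t((N/2)^\kappa)$. The main term is $\mathcal I_B(t\circ\beta)\Pi_s^Nf_\alpha$, where
\begin{equation}\label{eq:falpha}
\widehat{f_\alpha}(\xi):=\sum_{\theta\in\Sigma_N\setminus\Sigma_{N/2}}G(\theta,\alpha)\ind_{\abs{\xi-\theta}\le1/L_2}\,\hat f(\xi).
\end{equation}
Every such $\theta$ has order greater than $N/2$, so $\norm{f_\alpha}_2\lesssim N^{-c}\norm f_2$, with $c$ independent of $\kappa$. We apply Lemma~\ref{lem:multi} and sum over the at most $N^{(m+1)\kappa}$ values of $\alpha$. For small $\kappa$ this proves \eqref{eq:Z}.
\end{proof}

\begin{corollary}\label{cor:W}
For $R\ge1$ let
\[
\calW_Rf:=\sup_{t\in2^\NN}\ \sup_{\lambda\notin\maj_t(R)}V^2(H_u^\lambda f:u\in[t/2,t]).
\]
Then $\norm{\calW_Rf}_p\lesssim R^{-c_p}\norm f_p$.
\end{corollary}

\begin{proof}
The $1$-variation over $[t/2,t]$ is $O(\calM f)$. Hence $\calW_Rf\lesssim(\calM f\cdot\calW_R'f)^{1/2}$, where $\calW_R'f$ is the supremum of $\abs{H_u^\lambda f-H_s^\lambda f}$ over the same $t,\lambda$ and over $s,u\in[t/2,t]$.

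Let $\delta$ be a dyadic number comparable to a small negative power of $R$. Then $\delta t\ge1$ whenever $\maj_t(R)\ne\TT^m$. We apply \eqref{eq:box} with some $v\in(1,p)$, and then Proposition~\ref{prop:minor} and Theorem~\ref{thm:known}. This gives
\[
\norm{\calW'_Rf}_p\lesssim(\delta^{-k}R^{-c_p}+\delta^\sigma+\delta^{1/v'})\norm f_p,
\]
which suffices.
\end{proof}

\subsection{Major arcs}
\begin{proposition}\label{prop:major}
For every $\varepsilon>0$ there are $\varepsilon'>0$ and numbers $T_R>2R^3$, $R\in2^\NN$, with $\log T_R\lesssim R^\varepsilon$, such that
\[
\calT_Rf:=\sup_{\alpha\in\calF_R}\calN(H_t^\alpha f:t\ge T_R)
\]
satisfies $\norm{\calT_Rf}_p\lesssim R^{-\varepsilon'}\norm f_p$.
\end{proposition}

\begin{proof}
Let $N:=R^{C_p}$ with a large integer $C_p$, and let $T_R=t_{n_R}$ be the first $t_n\ge L_3(N)$. We will choose $C_p$ first and $\varrho$ afterwards.

\emph{Short variations.} Put $w_n(x):=\sum_{y\in\Omega_{t_{n+1}}\setminus\Omega_{t_n}}\abs{K(y)f(x-\calP(y))}$. For every $\alpha$,
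\[
V^2\big(H_t^\alpha f-H_{[t]}^\alpha f:t\ge T_R\big)\lesssim\Big(\sum_{n\ge n_R}w_n^2\Big)^{1/2}.
\]
Counting lattice points gives $\norm{w_n}_p\lesssim n^{\tau-1}\norm f_p$. We have $n_R\ge R^{2\varrho}$ and $(1-\tau)\min\{p,2\}>1$. So the $\ell^p$ norm of the right side is at most a negative power of $R$ times $\norm f_p$. It remains to treat $H^\alpha_{[t]}$.

\emph{Approximation for a fixed phase.} Put $E_t^\alpha:=H_{[t]}^\alpha-\mu^\alpha S_{[t]}^N$. We claim that for small $\varrho$,
\begin{equation}\label{eq:E}
\norm[\big]{\calN(E_t^\alpha f:t\ge T_R)}_2\lesssim N^{-c}\norm f_2,\qquad\alpha\in\calF_R.
\end{equation}
For $n>n_R$ let $\mathfrak m_n$ be the multiplier of $H_{t_n}^\alpha-H_{t_{n-1}}^\alpha$, and let $\psi_n:=\Psi_{t_n}-\Psi_{t_{n-1}}$. For dyadic $M\ge N$ with $L_3(M)\le t_{n-1}$, put
\[
\mathfrak m_n^M(\xi):=\sum_{\theta\in\Sigma_M}G(\theta,\alpha)\psi_n(\xi-\theta)\,\eta(L_2(M)\circ(\xi-\theta)).
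\]
Then $\abs{\mathfrak m_n-\mathfrak m_n^M}\lesssim M^{-c}$. On $\maj_{t_n}(M)$ this is \eqref{eq:R2}. Off that set both functions are $O(M^{-c})$, by \eqref{eq:weyl} and \eqref{eq:decay}.

Let $M(n)$ be the largest admissible $M$, and write
\[
\mathfrak m_n=\mathfrak m_n^N+\sum_{N<M\le M(n)}(\mathfrak m_n^M-\mathfrak m_n^{M/2})+(\mathfrak m_n-\mathfrak m_n^{M(n)}).
\]
We sum over $n$ and treat the three terms in reverse order.

Each value $M$ of $M(n)$ occurs $O(M^{2\varrho/\tau})$ times. Since $\calN\le V^1$, the last terms contribute $O(N^{2\varrho/\tau-c})$.

In $\mathfrak m_n^{M/2}$ we replace the cutoff $\eta(L_2(M/2)\circ\cdot)$ by $\eta(L_2(M)\circ\cdot)$. By \eqref{eq:decay} the error is $O((t_n/L_2(M))^{-c})$, and its sum over $t_{n-1}\ge L_3(M)$ is $O(M^{-c})$. After this replacement, the partial sums of $\mathfrak m_n^M-\mathfrak m_n^{M/2}$ applied to $f$ are increments of $S_{[t]}^Mf_\alpha$. Here $f_\alpha$ is defined by \eqref{eq:falpha} with $M$ in place of $N$. By Lemma~\ref{lem:multi} they contribute $O(M^{3\varrho-c})$, which is summable over dyadic $M>N$.

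Finally, by \eqref{eq:R1} the multiplier of $\mu^\alpha$ equals $G(\theta,\alpha)+O(L^{-1})$ on the support of $\eta(L_2\circ(\xi-\theta))$. So the partial sums of $\mathfrak m_n^N$ applied to $f$ differ from the increments of $\mu^\alpha S_{[t]}^Nf$ by increments of $S_{[t]}^Ng$, where $\norm g_2\lesssim L^{-1}\norm f_2$. Lemma~\ref{lem:multi} now proves \eqref{eq:E}.

\emph{Conclusion.} By Theorem~\ref{thm:known} and Lemma~\ref{lem:multi}, the operator in \eqref{eq:E} has norm $O(N^{3\varrho})$ on every $\ell^v$. By interpolation its norm on $\ell^p$ is $O(N^{3\varrho-c_p})$. We sum this over the at most $R^{m+1}$ elements of $\calF_R$, and use Lemma~\ref{lem:gauss} for the main term:
\[
\norm[\Big]{\sup_{\alpha\in\calF_R}\calN(H^\alpha_{[t]}f:t\ge T_R)}_p\lesssim N^{3\varrho}\big(R^{-c_p}+R^{m+1}N^{-c_p}\big)\norm f_p.
\]
Choose $C_p$ with $C_pc_p\ge m+2$. Then choose $\varrho$ so small that the right side decays in $R$ and $\log T_R\lesssim R^{2\varrho C_p}\le R^\varepsilon$.
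\end{proof}

\subsection{Summing the scales}
Let $\varepsilon$ be half of the exponent in Corollary~\ref{cor:W}, and take $T_R$ from Proposition~\ref{prop:major}. We prove the pointwise inequality
\begin{equation}\label{eq:pointwise}
\sup_\lambda\calN(H_t^\lambda f)\lesssim\calN(H_t^0f)+\calM f+\sum_{R\in2^\NN}\big(R^\varepsilon\calW_{R/2}f+\calT_Rf\big).
\end{equation}
Taking $\ell^p$ norms then gives \eqref{eq:main}.

Fix $\lambda$, and note that $H_t^\lambda=0$ for $t\le1$. For $j\ge1$, the \emph{level} of $j$ is the least $R\in\{1\}\cup2^\NN$ with $\lambda\in\maj_{2^j}(R)$. It is nondecreasing in $j$. Thus the blocks $[2^{j-1},2^j]$ of a given level form an interval, and we estimate $\calN$ on each such interval separately.

We will use the following bound. If $\lambda=\alpha+\beta$ and $\abs{2^j\circ\beta}\le\delta$ for all blocks in an interval $E$, then
\begin{equation}\label{eq:freeze}
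V^1(H_t^\lambda f-H_t^\alpha f:t\in E)\lesssim\sum_j\abs{2^j\circ\beta}\,\calM f\lesssim\delta\,\calM f.
\end{equation}
The last step holds because $\abs{2^j\circ\beta}$ at least doubles with $j$. At level $1$ we take $\alpha=0$ and $\delta=1$, which gives the first two terms of \eqref{eq:pointwise}.

Now consider a level $R\ge2$. Each of its blocks contributes at most $\calW_{R/2}f$. We use this for the $O(R^\varepsilon)$ blocks with $2^{j-1}<T_R$. For the other blocks, $\lambda=\alpha+\beta$ with $\ord\alpha\le R$ and $\abs{2^j\circ\beta}\le R$. Since $T_R>2R^3$, the pair $(\alpha,\beta)$ does not depend on $j$.

Only $O(\log R)$ of these blocks have $\abs{2^j\circ\beta}>1/R$, and each again contributes at most $\calW_{R/2}f$. The remaining blocks form an interval $E\subseteq[T_R,\infty)$. If $E$ is nonempty, then $\ord\alpha>R/2$, since otherwise their level would be smaller than $R$. By \eqref{eq:N} and \eqref{eq:freeze}, the interval $E$ contributes $O(\calT_Rf+R^{-1}\calM f)$. Summing over $R$ proves \eqref{eq:pointwise}. \qed

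\section{Proof of Theorem~\ref{Thm4}}\label{sec:4}
\subsection{A finite model}
Fix $t\in\NN$. We work on the group $\GG:=\prod_{i=1}^d\ZZ/t^{\deg P_i}\ZZ$ with its uniform probability measure. Let $Y:=[-t,t]^k\cap\ZZ^k$, and let $B\subseteq Y$ be a box. For $f\colon\GG\to\CC$ and $\Lambda\subseteq\TT^m$, put
\[
A^\lambda f(x):=\EE_{y\in Y}\ind_B(y)\ex(\lambda\cdot\calQ(y))f(x-\calP(y)),\qquad
\norm f_\Lambda:=\EE_{x\in\GG}\sup_{\lambda\in\Lambda}\abs{A^\lambda f(x)}.
\]
This is a seminorm. We write $\norm f_*$ when $\Lambda=\TT^m$.

Let $0<\delta<1/2$. In this section $C$ denotes constants that depend only on $(\calP,\calQ)$. A number, or the density of a set, is \emph{large} if it is at least $\delta^C$. The word \emph{few} means at most $\delta^{-C}$. A frequency is \emph{major} if it lies in $\maj_t(\delta^{-C})$. The dual group $\widehat\GG=\prod_it^{-\deg P_i}\ZZ/\ZZ$ has few major elements.

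\begin{proposition}\label{prop:inverse}
Let $(\calP,\calQ)$ be any linearly independent family of non-constant homogeneous integer polynomials. If $\abs f\le1$ and $\norm f_\Lambda\ge\delta$, then $\Lambda$ contains a major element.
\end{proposition}

We argue by induction on the number $d$ of components of $\calP$, for all $\calQ$ at once. The case $d=0$ is \eqref{eq:weyl}. The following consequence will be used in the induction.

\begin{lemma}\label{lem:fourier}
Suppose that Proposition~\ref{prop:inverse} holds for $(\calP,\calQ)$. If $\abs f\le1$ and $\norm f_*\ge\delta$, then $\abs{\EE_xf(x)\ex(\theta\cdot x)}$ is large for some major $\theta\in\widehat\GG$.
\end{lemma}

\begin{proof}
For a suitable $C$, the non-major $\lambda$ contribute less than $\delta/2$ to $\norm f_*$. For major $\lambda$, the functions $\ex(\lambda\cdot\calQ)$ can be approximated within $\delta/4$ on $Y$ by few functions of the same form. Hence $\EE_x\abs{A^{\lambda_0}f}^2$ is large for some $\lambda_0$. Expand this by Plancherel's theorem. By \eqref{eq:weyl}, the non-major $\theta$ contribute at most half, and there are few major ones.
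\end{proof}

Now let $d\ge1$. We may assume $t\ge\delta^{-C}$, as otherwise every frequency is major. Let $D$ be the largest degree in $\calP$. Choose $v\in\ZZ^k$ at which some component of degree $D$ does not vanish. Applying an integer matrix of determinant $\pm1$ to the components of degree $D$ induces an automorphism of $\GG$. We may therefore assume that $\deg P_d=D$, that $P_d(v)\ne0$, and that all other components of degree $D$ vanish at $v$.

Write $\calP=(\calP',P_d)$ and $x=(x',x_d)\in\GG'\times Z$, where $Z=\ZZ/t^D\ZZ$ is also viewed as a subgroup of $\GG$. The inductive hypothesis applies to both $(\calP',\calQ)$ and $(\calP',(\calQ,P_d))$. Put $\Delta_bf(x):=f(x+b)\overline{f(x)}$ and $\Delta_h:=\Delta_{h_1}\cdots\Delta_{h_s}$. The Gowers norms in the direction $Z$ are
\[
\norm f_{U^s}^{2^s}:=\EE_{x\in\GG}\EE_{h\in Z^s}\Delta_hf(x).
\]

\subsection{Control by Gowers norms}
We use the following case of the box norm estimate of Kravitz, Kuca and Leng \cite[Theorem 1.1]{KKL}. The first polynomial has strictly the largest degree, so all directions in their conclusion equal the basis vector $e_D$.

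\begin{theorem}\label{thm:KKL}
For $D\ge2$ and $E\ge1$ there are $s$ and $C$ with the following property. Let $0<\delta<1/2$ and $M\ge\delta^{-C}$. Let $F,F_0,\dots,F_E$ be $1$-bounded functions on $\ZZ^{D+1}$ supported in $[(E+2)M^D]^{D+1}$, and suppose that
\[
\abs[\Big]{\sum_w\EE_{z\in[M]}F\big(w+(z,z^2,\dots,z^D,0)\big)\prod_{j=0}^EF_j(w+jze_{D+1})}\ge\delta M^{D(D+1)}.
\]
Then
\[
\sum_w\EE_{h,h'\in([-M^D,M^D]\cap\ZZ)^s}\Delta_{(h_1-h_1')e_D}\cdots\Delta_{(h_s-h_s')e_D}F(w)\ge\delta^CM^{D(D+1)}.
\]
\end{theorem}

\noindent The last expression is a power of a box norm, so it is nonnegative for every $F$.

\begin{lemma}\label{lem:gowers}
There is $s\ge2$, depending only on $(\calP,\calQ)$, such that $\norm f_{U^s}$ is large whenever $\abs f\le1$ and $\norm f_*\ge\delta$.
\end{lemma}

\begin{proof}
Let $M\le t$ be an integer comparable to a small multiple of $\delta t$. In the definition of $A^\lambda f$, replace $y$ by $y+zv$ with $z\in[M]$, at a cost of $O(M/t)$. Average over $z$ and fix a suitable $y$. Write $\calP(y)-\calP(y+zv)=\sum_{i=1}^Dz^iv_i$, so that $v_D=-P_d(v)e_d$. With $E$ the largest degree in $\calQ$, we get
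\begin{equation}\label{eq:line}
\EE_x\sup_{\deg Q\le E}\abs[\Big]{\EE_{z\in[M]}\ex(Q(z))f\Big(x+\sum_iz^iv_i\Big)}\ge\delta/2,
\end{equation}
where $Q$ runs over real polynomials in one variable. We claim that for some $s$ the quantity
\begin{equation}\label{eq:diff}
M^{-Ds}\sum_{h\in\ZZ^s,\ \abs h\le2M^D}\abs[\big]{\EE_x\Delta_{h_1v_D}\cdots\Delta_{h_sv_D}f(x)}
\end{equation}
is large.

If $D=1$, apply the Cauchy--Schwarz inequality $E+1$ times in $z$. This removes the phase, and averaging over $x$ gives the claim with $s=E+1$.

Let $D\ge2$. For $x\in\GG$, let $F^x(w):=f(x+\sum_{i\le D}w_iv_i)$, restricted to $w\in[(E+2)M^D]^{D+1}$. By translation invariance in \eqref{eq:line}, a large set of $x$ has the following property. There are polynomials $Q_{w'}$ of degree at most $E$, indexed by $w'=(w_1,\dots,w_D)$, such that
\[
\EE_{w\in[M^D]^{D+1}}\EE_{z\in[M]}\ex(Q_{w'}(z))F^x\big(w+(z,\dots,z^D,0)\big)\ge\delta/4.
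\]
For $n\le E$, the powers $(u+jz)^n$ with $0\le j\le E$ span the binary forms of degree $n$. Hence $Q_{w'}(z)=\sum_{j=0}^Eq_{j,w'}(u+jz)$ identically, for some real polynomials $q_{j,w'}$.

We apply Theorem~\ref{thm:KKL} with $F_j(w):=\ex(q_{j,w'}(w_{D+1}))$, where $F_0$ is restricted to $[M^D]^{D+1}$ and the other $F_j$ to the larger cube. By nonnegativity we may average the conclusion over all $x\in\GG$. For each $w$ and $h$, the average of $\Delta_{h_1e_D}\cdots\Delta_{h_se_D}F^x(w)$ over $x$ is either zero or the average in \eqref{eq:diff}. This proves the claim.

The map $h_i\mapsto h_iv_D\in Z$ is $O(1)$-to-one on $\abs{h_i}\le2M^D$, and $M/t$ is large. So $\EE_{b\in Z^s}\abs{\EE_x\Delta_bf}$ is large. By the Cauchy--Schwarz inequality, so is
\[
\EE_{b\in Z^s}\EE_{x'}\abs{\EE_{x_d}\Delta_bf}^2=\norm f_{U^{s+1}}^{2^{s+1}}.\qedhere
\]
\end{proof}

\subsection{Functions that are characters in the last variable}
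\begin{lemma}\label{lem:char}
Let $\psi(x)=u(x')\ex(\xi(x')x_d)$, where $\abs u\le1$ and $\xi\colon\GG'\to\widehat Z$ is arbitrary. Suppose that $\norm\psi_\Lambda\ge\delta$. Then $\Lambda$ contains a major element, and there is a major $\xi_0\in\widehat Z$ for which the set $\{x':u(x')\ne0,\ \xi(x')=\xi_0\}$ is large.
\end{lemma}

\begin{proof}
Let $\rho(\xi_0)$ be the density of this set. We first show that $\max\rho$ is large whenever $\norm\psi_*\ge\delta/2$.

Choose $g$ with $\abs g\le1$, and $\lambda(x)$, so that $\norm\psi_*=\EE_xg(x)A^{\lambda(x)}\psi(x)$. The Cauchy--Schwarz inequality in $(x',y)$ gives
\[
\norm\psi_*^2\le\EE_{b\in Z}\EE_x\Delta_bg(x)\,A^{\lambda(x+b)-\lambda(x)}(\Delta_b\psi)(x)\le\EE_{b\in Z}\norm{\Delta_b\psi}_*.
\]
The function $\Delta_b\psi=\abs{u(x')}^2\ex(\xi(x')b)$ does not depend on $x_d$. So its seminorm coincides with the one defined by $(\calP',\calQ)$ on $\GG'$. We apply Lemma~\ref{lem:fourier} to a large set of $b$. Since there are few major frequencies, a single $\theta\in\widehat{\GG'}$ makes the left side of
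\[
\EE_b\abs[\big]{\EE_{x'}\abs{u}^2\ex(\theta\cdot x'+\xi(x')b)}^2
=\sum_{\xi_0}\abs[\big]{\EE_{x'}\abs u^2\ex(\theta\cdot x')\ind_{\xi=\xi_0}}^2\le\max\rho
\]
large. Thus $\max\rho\ge\delta^{C_1}$ for some constant $C_1$.

Call $\xi_0$ popular if $\rho(\xi_0)\ge\delta^{C_1}$. By what we have just shown, the part of $\psi$ where $\xi(x')$ is not popular has $\norm\cdot_*$ less than $\delta/2$. There are few popular values, so $\norm{\psi\ind_{\xi=\xi_0}}_\Lambda$ is large for one of them. Now
\[
\abs[\big]{A^\lambda(\psi\ind_{\xi=\xi_0})(x)}=\abs[\big]{\EE_y\ind_B(y)\ex\big(\lambda\cdot\calQ(y)-\xi_0P_d(y)\big)(u\ind_{\xi=\xi_0})(x'-\calP'(y))}.
\]
We apply the inductive hypothesis to $(\calP',(\calQ,P_d))$ and the set $\Lambda\times\{-\xi_0\}$. It gives $\lambda\in\Lambda$ such that $(\lambda,-\xi_0)$ is major.
\end{proof}

\subsection{Degree lowering}
We now complete the inductive step. Choose $g$ with $\abs g\le1$, and $\lambda(x)\in\Lambda$, so that $\EE_xg(x)A^{\lambda(x)}f(x)\ge\delta/2$. Define the dual function
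\begin{equation}\label{eq:dual}
F:=\EE_{y\in Y}F_y,\qquad F_y(x):=\ind_B(y)\,g(x+\calP(y))\,\ex\big(\lambda(x+\calP(y))\cdot\calQ(y)\big).
\end{equation}
Every function $\psi$ satisfies
\begin{equation}\label{eq:pair}
\abs{\EE_xF(x)\psi(x)}=\abs{\EE_xg(x)A^{\lambda(x)}\psi(x)}\le\norm\psi_\Lambda.
\end{equation}
Taking $\psi=f$ shows that $\EE\abs F^2\ge\delta^2/4$. Taking $\psi=\overline F$ then shows that $\norm{\overline F}_*$ is large. By Lemma~\ref{lem:gowers}, $\norm F_{U^s}$ is large.

Suppose that $s=l+2$ with $l\ge1$. We show that $\norm F_{U^{s-1}}$ is large. For $x'\in\GG'$ and $h\in Z^l$, let $\xi_h(x')\in\widehat Z$ maximise $\abs{\EE_{x_d}\Delta_hF(x)\ex(\xi x_d)}$. The $U^2$ norm on $Z$ is the $\ell^4$ norm of the Fourier transform. Hence this maximum is large on a large set $\mathcal G$ of pairs $(x',h)$.

Choose $u_h(x')$ unimodular on $\mathcal G$ and zero elsewhere, so that with $\psi_h(x):=u_h(x')\ex(\xi_h(x')x_d)$ the average
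\[
\EE_{x,h}\,\psi_h(x)\Delta_hF(x)
\]
is positive and large. Expand the factor $F(x+h_1+\dots+h_l)$ by \eqref{eq:dual}. Every other factor of $\Delta_hF(x)$ is independent of some $h_i$. For fixed $(x,y)$ we apply the Cauchy--Schwarz inequality once for each $h_i$. It follows that
\[
\EE_{h^0,h^1\in Z^l}\EE_{x,y}\prod_{\omega\in\{0,1\}^l}\mathcal C^{\omega}\Big[\psi_{h^\omega}(x)\,F_y\Big(x+\sum_ih_i^{\omega_i}\Big)\Big]
\]
is large. Here $h^\omega:=(h_i^{\omega_i})_i$, and $\mathcal C^\omega$ is complex conjugation applied $\omega_1+\dots+\omega_l$ times.

For fixed $(h^0,h^1)$, the product of the factors $F_y$ again has the form \eqref{eq:dual}, with a new $g$ and a new function $\lambda(\cdot)$ taking values in $\TT^m$. As in \eqref{eq:pair}, we conclude that $\norm{\prod_\omega\mathcal C^\omega\psi_{h^\omega}}_*$ is large for a large set of $(h^0,h^1)$. We apply Lemma~\ref{lem:char} to these products. For a large set of $(x',h^0,h^1)$, all pairs $(x',h^\omega)$ lie in $\mathcal G$ and
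\[
\sum_\omega(-1)^{\omega_1+\dots+\omega_l}\xi_{h^\omega}(x')
\]
is major.

There are few major values, so we may fix the value of this sum. We also fix $h^1$. On a large subset of $\mathcal G$ we then have $\xi_h(x')=\sum_{i=1}^l\xi^i(x',h)$, where $\xi^i$ takes values in $\widehat Z$ and does not depend on $h_i$. Consequently
\[
\EE_{x',h}\abs[\Big]{\EE_{x_d}\Delta_hF(x)\,\ex\Big(\sum_i\xi^i(x',h)x_d\Big)}^2
=\EE_{x,b,h}\Delta_h\Delta_bF(x)\prod_i\ex(\xi^i(x',h)b)
\]
is large. On the right, every factor except $\Delta_bF(x+h_1+\dots+h_l)$ is independent of some $h_i$. Another $l$ applications of the Cauchy--Schwarz inequality bound its $2^l$-th power by $\norm F_{U^{l+1}}^{2^{l+1}}$. Thus $\norm F_{U^{s-1}}$ is large.

After boundedly many steps, $\norm F_{U^2}$ is large. Choosing the largest Fourier coefficient in $x_d$ for each $x'$ gives a function $\psi$ as in Lemma~\ref{lem:char} with $\abs{\EE F\psi}$ large. By \eqref{eq:pair}, $\norm\psi_\Lambda$ is large. Lemma~\ref{lem:char} shows that $\Lambda$ contains a major element. This proves Proposition~\ref{prop:inverse}. \qed

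\subsection{The $\ell^2$ estimate}
Let $Tf(x):=A^{\lambda(x)}f(x)$ on $\GG$, where each $\lambda(x)\notin\maj_t(R)$. Proposition~\ref{prop:inverse} gives $\norm{Tf}_{L^1(\GG)}\lesssim R^{-c}\norm f_\infty$. Since $\norm{Tf}_\infty\le\norm f_\infty$, we get
\[
\norm{Tf}_{L^2(\GG)}\lesssim R^{-c}\norm f_{L^\infty(\GG)}.
\]

Next, $\abs{Tf}\le\nu*\abs f$, where $\nu$ is the law of $\calP(y)$ for $y$ uniform in $Y$. For each $R'\ge1$, the set $\maj_t(R')$ contains $O(R'^C)$ elements of $\widehat\GG$. By \eqref{eq:weyl} it follows that $\sum_\theta\abs{\hat\nu(\theta)}^u\lesssim1$ for a large fixed $u$. The inequalities of H\"older and Hausdorff--Young then give
\[
\norm{Tf}_{L^2(\GG)}\lesssim\norm f_{L^w(\GG)},\qquad1/w=1/2+1/u.
\]
As $w<2$, interpolation yields $\norm{Tf}_{L^2(\GG)}\lesssim R^{-c}\norm f_{L^2(\GG)}$.

To return to $\ZZ^d$, use this estimate with $t'=C_2t$ in place of $t$. Here $C_2$ is a large integer such that $\abs{P_i(y)}\le t'^{\deg P_i}/8$ for $\abs y\le t$. Note that $\maj_{t'}(R)\subseteq\maj_t(R)$. On the middle half of a fundamental box of $\GG$ there is no wrap-around. Cover $\ZZ^d$ by such middle halves, with the fundamental boxes having bounded overlap, and sum the squared estimates. This proves Theorem~\ref{Thm4}. \qed

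\section{Proofs of the remaining results}\label{sec:5}
Denote the homogeneous basis used above by $\calP_0\colon\ZZ^k\to\ZZ^{d_0}$. A general mapping as in Theorem~\ref{Thm1} equals $\mathbf L\calP_0$ for an integer matrix $\mathbf L$.

\subsection{Theorems~\ref{Thm1} and \ref{Thm2}}
We use Calder\'on's transference argument \cite{Ca}. Restrict $t$ to a bounded range. Apply \eqref{eq:main} for $\calP_0$ to the function $n\mapsto f(S^{-\mathbf Ln}x)\ind_{\abs n\le M}$ on $\ZZ^{d_0}$. Integrate in $x$, divide by $M^{d_0}$ and let $M\to\infty$. Then remove the restriction on $t$.

This proves the inequality in Theorem~\ref{Thm2}, with a constant independent of $\mathbf L$. The supremum over $Q$ is measurable because the sums are continuous in $Q$. At almost every $x$ the $r$-variation is finite for all $Q\in\calV$ at once, which gives the convergence. Taking the $S_i$ to be the shifts on $X=\ZZ^d$ proves Theorem~\ref{Thm1} in general. \qed

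\subsection{Theorem~\ref{Thm3}}
Now $\calP=\mathbf L\calP_0$ with a real matrix $\mathbf L$. The same transference argument for flows reduces the theorem to $\calP_0$. By continuity and monotone convergence, it suffices to consider finitely many $t$ and finitely many $Q$.

For $\epsilon>0$ put $f_\epsilon(n):=f(\epsilon\circ n)$ and $K_\epsilon(y):=\epsilon^kK(\epsilon y)$. The kernel $K_\epsilon$ satisfies \eqref{eq:K}, and $Q(\epsilon\,\cdot)\in\calV$. The increment of the discrete operator for these data, between the parameters $s/\epsilon$ and $t/\epsilon$, is
\[
\sum_{\epsilon y\in\Omega_t\setminus\Omega_s}\epsilon^kf\big(\epsilon\circ n-\calP_0(\epsilon y)\big)\ex(Q(\epsilon y))K(\epsilon y).
\]
This is a Riemann sum for $(\calH_t^{\calP_0,Q}-\calH_s^{\calP_0,Q})f(\epsilon\circ n)$, and the error tends to zero uniformly in $n$. Both seminorms depend only on increments, and the points $\epsilon\circ n$ involved lie in a fixed compact set. Multiply the $p$-th power of \eqref{eq:main} by $\epsilon^{\sum_i\deg P_i}$ and let $\epsilon\to0$. \qed

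\subsection{Corollary~\ref{Cor}}
Take the Fourier transform in $x'$. At the frequency $\xi'$ the operator becomes $H_t^{\calP,Q}$ evaluated at $x$, with $Q=\xi'\cdot\calQ_x\in\calV$. The corollary follows from Theorem~\ref{Thm1} with $p=2$ and Plancherel's theorem. \qed

\end{document}
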